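\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}

\newcommand{\bdy}{\partial}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\tr}{\operatorname{tr}}

\title{Essential surfaces that survive homology cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that non-Haken homology spheres do not generate the smooth homology cobordism group, and that small knots do not generate the smooth concordance group. For example, every homology sphere homology cobordant to $\Sigma(2,3,11,13)$ contains an incompressible surface, and every knot concordant to the pretzel knot $P(-2,3,11,13)$ has a closed essential surface in its exterior. More generally, the manifolds or knots with at most $N$ essential surfaces generate a subgroup whose quotient has infinite rank.
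\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Let $Y$ be an integral homology 3-sphere and $K$ a knot in $S^3$. How many of the essential surfaces in $Y$ can be removed by a smooth homology cobordism? How many of those in the exterior of $K$ can be removed by a smooth concordance?

Surfaces of non-negative Euler characteristic can always be removed. Kirby and Lickorish \cite{KL} showed that $K$ is concordant to a prime knot, and Livingston \cite{Liv} showed that $Y$ is homology cobordant to an irreducible manifold. Myers \cite{Myers} improved both of these to hyperbolic representatives. The remaining step would be to remove the surfaces of higher genus, making $Y$ {\it non-Haken} (irreducible, with no incompressible surface of positive genus) and $K$ {\it small} (with no closed essential surface in its exterior). As far as we know, it has been open whether this is always possible, in either setting.

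Several other families are known to be too sparse. The homology cobordism group $\Theta$ is not generated by Seifert fibered spaces \cite{HHSZ}, nor, by recent work of Mares, Nozaki and Taniguchi \cite{MNT}, by graph manifolds. Non-Haken manifolds, on the other hand, are typically hyperbolic, and can have arbitrarily large Heegaard genus \cite{Agol}. The closest result to ours is due to Daemi \cite{Daemi}: a Seifert homology sphere with Fintushel--Stern invariant $R \ge 5$ is not homology cobordant to any homology sphere whose flat $SU(2)$ connections are all non-degenerate. This does not decide the question. A non-Haken homology sphere has finitely many flat connections, but nothing forces them to be non-degenerate. Moreover, a connected sum is degenerate as soon as two of its summands carry irreducible flat connections.

To state our results, call a non-empty, 2-sided, embedded surface a {\it system} if its components are incompressible, none is a sphere or boundary parallel, and no two are parallel. For irreducible $Y$, let $s(Y)$ be the number of isotopy classes of systems in $Y$. Let $s(K)$ be the number of isotopy classes of systems in the exterior of $K$ whose boundary is empty or meridional. Thus $s(Y)=0$ exactly when $Y$ is non-Haken. A knot with an essential meridional surface also has a closed one \cite[Theorem 2.0.3]{CGLS}, so $s(K)=0$ exactly when $K$ is small.

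\begin{thm}
\label{t:Manifolds}
For $N \ge 0$, let $\Theta_N \subset \Theta$ be the subgroup generated by the irreducible homology spheres $Y$ with $s(Y) \le N$. Then:
	\begin{enumerate}
		\item $\Theta/\Theta_N$ has infinite rank for every $N$.
		\item $\Sigma(2,3,11,13)$ has infinite order in $\Theta/\Theta_0$.
	\end{enumerate}
\end{thm}

The same proof applies to the $\Z/2$-homology cobordism group of $\Z/2$-homology spheres. An equivariant form of it gives the corresponding statement for the concordance group $\mathcal C$.

\begin{thm}
\label{t:Knots}
For $N \ge 0$, let $\mathcal C_N \subset \mathcal C$ be the subgroup generated by the knots $K$ with $s(K) \le N$. Then:
	\begin{enumerate}
		\item $\mathcal C/\mathcal C_N$ has infinite rank for every $N$.
		\item The pretzel knot $P(-2,3,11,13)$ has infinite order in $\mathcal C/\mathcal C_0$.
	\end{enumerate}
\end{thm}

By Theorem \ref{t:Manifolds}, any homology sphere in the class of $\Sigma(2,3,11,13)$ has a Haken prime summand. So the step proposed above is impossible in both settings:

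\begin{cor}
\label{c:Examples}
Every homology sphere that is homology cobordant to $\Sigma(2,3,11,13)$ contains a closed incompressible surface of positive genus. No knot concordant to $P(-2,3,11,13)$ is small.
\end{cor}

Both theorems come from lower bounds on the dimension of a space of representations. In Section~\ref{s:Representations} we use the theory of Culler and Shalen \cite{CS} to show that this dimension is at most $4s$. In Section~\ref{s:Instantons} we prove that it stays large throughout certain homology cobordism and concordance classes (Proposition \ref{p:Dimension}). The tool is the $SO(3)$ moduli space of Fintushel and Stern \cite{FS85}, in the form developed by Furuta \cite{Furuta}, Fintushel--Stern \cite{FS90} and Hedden--Kirk \cite{HK11, HK12}. We place it on a cobordism followed by its reverse, where the energy is exactly the amount needed for compactness to fail. Extracting flat connections from such a failure is a familiar device \cite{Taubes, Daemi}, as is the use of invariant connections on double branched covers \cite{CoS, PS}. Here we show that the flat connections on the middle 3-manifold must carry a non-zero characteristic class, in the manner of Lusternik--Schnirelmann theory. This requires no non-degeneracy of that 3-manifold. The theorems are deduced in Section~\ref{s:Proofs}.

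\section{Representations and essential surfaces}
\label{s:Representations}

All manifolds below are smooth and oriented. For a connection $A$ on an oriented $\R^3$-bundle over a 4-manifold, we write
\[\kappa(A)=\frac{1}{8\pi^2}\int \tr(F_A \wedge F_A).\]
On a closed manifold this is the integer $-p_1$. If $A$ is an {\it instanton}, meaning that $F_A^+=0$, then $\kappa(A) \ge 0$, with equality only when $A$ is flat.

\begin{dfn}
Let $Y$ be a closed 3-manifold and $\rho \colon \pi_1(Y) \to SO(3)$ a representation. Extend the corresponding flat connection to a connection $A$ over a compact 4-manifold bounded by $Y$. The {\it Chern--Simons invariant} $\cs(\rho) \in \R/\Z$ is the class of $\kappa(A)$.
\end{dfn}

We use the standard properties of this invariant (see \cite{HK11}). It is locally constant in $\rho$, changes sign with the orientation, is additive under connected sum, and is multiplied by the degree on passing to a finite cover. In particular, if the image of $\rho$ has finite order $p$, then $p\cs(\rho)=0$.

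\begin{dfn}
For a $\Z/2$-homology sphere $Y$, let $R(Y)$ be the space of conjugacy classes of representations $\pi_1(Y) \to SO(3)$. For a knot $K$, let $T(K)$ be the space of conjugacy classes of representations $\pi_1(S^3 \setminus K) \to SO(3)$ that send a meridian $\mu$ to an element of order two.
\end{dfn}

These spaces are compact and semialgebraic, and we write $\dim$ for their real dimension. The double branched cover $Y$ of $K$ is a $\Z/2$-homology sphere. If $\tau$ is the covering involution and $x$ is a fixed point, then
\[\pi_1(S^3 \setminus K)/\langle\!\langle \mu^2 \rangle\!\rangle \cong \pi_1(Y,x) \rtimes \Z/2.\]
Hence a point of $T(K)$ is the conjugacy class of a pair $(\rho,u)$, where $\rho$ is a representation of $\pi_1(Y,x)$, the element $u$ has order two, and $\rho \circ \tau_*=u\rho u^{-1}$.

\begin{dfn}
For $v \ge 1$, let $\Lambda_v \subset \R/\Z$ be the subgroup of elements whose order is finite and not divisible by $2^v$. Let $R_v(Y) \subset R(Y)$ and $T_v(K) \subset T(K)$ be the subsets on which $\cs(\rho) \notin \Lambda_v$.
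\end{dfn}

\begin{lem}
\label{l:Free}
The sets $R_v(Y)$ and $T_v(K)$ are unions of components of $R(Y)$ and $T(K)$. At each of their points, the image of $\rho$ has trivial centralizer in $SO(3)$.
\end{lem}

\begin{proof}
The first claim holds because $\cs$ is locally constant. If the centralizer is non-trivial, then the image of $\rho$ is conjugate into $O(2)$. Since $H^1(Y;\Z/2)=0$, it is conjugate into $SO(2)$. It is then a quotient of $H_1(Y)$, so it has odd order, and $\cs(\rho) \in \Lambda_v$.
\end{proof}

\begin{lem}
\label{l:FewSurfaces}
If $Y$ is an irreducible $\Z/2$-homology sphere, then $\dim R(Y) \le 4s(Y)$. If $K$ is a knot, then $\dim T(K) \le 4s(K)$.
\end{lem}

\begin{proof}
Let $M$ be $Y$ or the exterior of $K$, and let $N$ be $s(Y)$ or $s(K)$. We may assume $N$ is finite. Let $\mathcal X$ be the $SL_2(\C)$ character variety of $M$, restricted by the equation $\tr \mu=0$ in the knot case. Suppose the lemma is false. Since $H^2(M;\Z/2)=0$, every $SO(3)$ representation lifts to $SU(2)$. So there is an irreducible component $Z$ of $\mathcal X$ whose set $Z_0$ of $SU(2)$ characters has real dimension greater than $4N$.

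Let $S$ be one of the $N$ systems. It has at most $N$ components, since subsystems with different numbers of components are not isotopic. Each component separates $M$. Hence $\pi_1(M)$ is generated by the fundamental groups of the at most $N+1$ pieces of $M \setminus S$. Let $q_S$ be the map that restricts a character to all of these pieces. An $SU(2)$ representation is determined up to conjugacy by its character. So a point in a given fiber of $q_S|_{Z_0}$ is determined by at most $N$ conjugating elements of $SU(2)$, and the fiber has dimension at most $3N$. It follows that $\dim q_S(Z_0)>N$.

Trace functions are real on $Z_0$, so a complex polynomial relation among them gives a real relation on $Z_0$. The traces of loops in $M \setminus S$ therefore generate a field of functions on $Z$ of transcendence degree greater than $N$. Thus we may choose, for each system $S$ in turn, a loop $\gamma_S \subset M \setminus S$ so that the $N$ functions $\tr \gamma_S$ are algebraically independent on $Z$.

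We claim that some curve in $Z$ has an ideal point at which all of these functions have poles. If $N=0$ then any curve will do, and one exists because $\dim Z>0$. Otherwise the functions define a dominant map $Z \to \C^N$. Its image contains all but finitely many points of some line $t \mapsto p+(t,\dots,t)$. Choose a curve in $Z$ that dominates this line, and an ideal point over $t=\infty$.

By \cite{CS} (see also \cite[Sections 1.2--1.3]{CGLS}), there is a non-empty essential surface in $M$ such that the trace of every loop in its complement is finite at this ideal point. In the knot case $\tr \mu$ is finite there, so the surface may be chosen disjoint from $\mu$. Its boundary is then empty or meridional. After we discard parallel copies it is isotopic to one of the systems $S$. But then $\tr \gamma_S$ is finite at the ideal point, a contradiction.
\end{proof}

Next we describe the manifolds and knots to which our lower bound applies.

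\begin{dfn}
\label{d:Seifert}
Let $a_1,\dots,a_n \ge 2$ be pairwise coprime, with $n \ge 3$ and product $a$. Let $\Sigma=\Sigma(a_1,\dots,a_n)$ be the Seifert fibered homology sphere, oriented as the link of a singularity. Define $0<b_i<a_i$ by $b_i\,a/a_i \equiv -1 \pmod{a_i}$, and define integers $b$ and $m(\Sigma)$ by
\[b=\frac 1a+\sum_{i=1}^n \frac{b_i}{a_i}, \qquad m(\Sigma)=b-2.\]
Let $v(\Sigma)$ be the exponent of $2$ in $a$. Finally, let $K_\Sigma$ be a Montesinos knot with double branched cover $\Sigma$, whose covering involution $\tau$ reverses the circle action: $\tau(t \cdot z)=t^{-1} \cdot \tau(z)$ \cite{Mon}.
\end{dfn}

Let $C$ be obtained from the orbifold $(\Sigma \times D^2)/S^1$ by deleting neighborhoods of its $n$ cone points. Its boundary consists of $\Sigma$ and lens spaces $L_1,\dots,L_n$, where $|\pi_1(L_i)|=a_i$. Let $e \in H^2(C)$ be the Euler class of the line bundle $(\Sigma \times D^2 \times \C)/S^1$. We need the following facts from \cite{FS85}.
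	\begin{enumerate}
		\item $\pi_1(C)$ is the quotient of $\pi_1(\Sigma)$ by the central class of a regular fiber. In particular $H_1(C)=0$.
		\item $H^2(C) \cong \Z$ and $e \cdot e=-1/a$. As the intersection form takes values in $\frac 1a\Z$, the class $e$ is a generator.
		\item The moduli space of $SO(3)$ instantons determined by $e$ has formal dimension $R(a_1,\dots,a_n)$. By Neumann and Zagier \cite{NZ}, this number is $2b-3=2m(\Sigma)+1$.
	\end{enumerate}
Using complex conjugation on $D^2$ and on $\C$, the involution $\tau$ extends over $C$ with $\tau^*e=-e$.

\begin{lem}
\label{l:Denominators}
Every $\rho \in R(\Sigma)$ satisfies $a\cs(\rho)=0$. In particular, $R_v(\Sigma)$ and $T_v(K_\Sigma)$ are empty when $v>v(\Sigma)$.
\end{lem}

\begin{proof}
Since $H_1(\Sigma)=0$, a non-trivial $\rho$ has trivial centralizer, as in Lemma \ref{l:Free}. So $\rho$ kills the fiber and extends over $\pi_1(C)$. Hence $-\cs(\rho)$ is a sum of Chern--Simons invariants of the $L_i$, and each of these is killed by $a$.
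\end{proof}

\begin{lem}
\label{l:Family}
For all $m,v \ge 1$ there is a Seifert homology sphere $\Sigma_{m,v}$ with $m(\Sigma_{m,v})=m$ and $v(\Sigma_{m,v})=v$. We may take $\Sigma_{1,1}=\Sigma(2,3,11,13)$.
\end{lem}

\begin{proof}
Let $n=m+3$ and $a_1=2^v$. Choose pairwise coprime odd numbers $a_2,\dots,a_{n-1}$ so that $\sum_{i<n} 1/a_i<1$. By the Chinese remainder theorem, choose $a_n>1$ so that $a/a_i \equiv 1 \pmod{a_i}$ for all $i<n$. Then $b_i=a_i-1$ for $i<n$, and so
\[b=(n-1)-\sum_{i<n}\frac 1{a_i}+\left(\frac{b_n}{a_n}+\frac 1a\right).\]
Both the sum and the final parenthesis lie strictly between $0$ and $1$. Hence the integer $b$ equals $n-1=m+2$. The tuple $(2,3,11,13)$ satisfies these conditions, since $429 \equiv 1 \pmod 2$, $286 \equiv 1 \pmod 3$ and $78 \equiv 1 \pmod{11}$.
\end{proof}

Note that $-\frac 12+\frac 13+\frac 1{11}+\frac 1{13}=\frac 1{858}$. So for $\Sigma=\Sigma(2,3,11,13)$ we may take $K_\Sigma$ to be $P(-2,3,11,13)$ or its mirror image, according to orientation conventions.

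\section{Instantons on a doubled cobordism}
\label{s:Instantons}

This section is devoted to the following lower bound.

\begin{pro}
\label{p:Dimension}
Let $\Sigma$ be a Seifert homology sphere with $m=m(\Sigma) \ge 1$ and $v=v(\Sigma) \ge 1$, and let $c \ge 1$.
	\begin{enumerate}
		\item If $\#^c\Sigma$ is $\Z/2$-homology cobordant to a sum $Y_1 \# \cdots \# Y_r$ of $\Z/2$-homology spheres, then $\dim R_v(Y_j) \ge 2m$ for some $j$.
		\item If $\#^c K_\Sigma$ is concordant to $K_1 \# \cdots \# K_r$, then $\dim T_v(K_j) \ge m$ for some $j$.
	\end{enumerate}
\end{pro}

The first bound is sharp: for the manifolds of Lemma \ref{l:Family}, the space $R(\Sigma)$ has dimension at most $2n-6=2m$ \cite{FS90}.

We treat the two statements together, as Case 1 and Case 2. In Case 1, let $W$ be the given cobordism from $\#^c\Sigma$ to $Y=Y_1 \# \cdots \# Y_r$. In Case 2, let $Y_j$ be the double branched cover of $K_j$, and let $W$ be the double cover of $S^3 \times I$ branched along the concordance. This is again a $\Z/2$-homology cobordism from $\#^c\Sigma$ to $Y=Y_1 \# \cdots \# Y_r$.

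Let $Q$ be the boundary connected sum of $c$ copies of $C$, formed along the components $\Sigma$. Set
\[V=W \cup_Y (-W), \qquad X=Q \cup_{\#^c\Sigma} V.\]
The boundary of $X$ consists of lens spaces and one copy of $\#^c\Sigma$. We have $H^1(X;\Z/2)=0$ and an orthogonal decomposition
\[H^2(X)=H^2(C)^{\oplus c} \oplus H^2(V),\]
in which $H^2(V)$ is finite of odd order. In particular $b_1(X)=b^+(X)=0$. From now on $e$ denotes the generator of the first summand. In Case 2 we form the boundary connected sums equivariantly at fixed points. Then $\tau$ extends over $X$, and $\tau^*e=-e$. Fix a base point $x \in Y$, which in Case 2 is a fixed point of $\tau$.

Attach cylindrical ends to $X$ and choose a metric, $\tau$-invariant in Case 2. Let $L$ be the line bundle with Euler class $e$, and let $E=L \oplus \R$. Choose a connection $A_0$ on $E$ that respects this splitting, is flat on the ends, and is trivial over $V$. Then $\kappa(A_0)=-e \cdot e=1/a$. The flat limits of $A_0$ are non-degenerate, as each is either a connection on a lens space or the trivial connection on a homology sphere.

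\begin{dfn}
Let $\B$ be the space of connections that differ from $A_0$ by a form in $L^2_{3,\delta}$, modulo the $SO(3)$ gauge transformations $g$ with $\nabla_{A_0}g \in L^2_{3,\delta}$. Here $\delta>0$ is a small exponential weight. A connection is {\it reducible} if it has non-trivial stabilizer. Let $\B^* \subset \B$ be the set of irreducible classes, and $\M \subset \B$ the set of instantons.
\end{dfn}

We use three standard facts about this setting. They are developed in \cite[Chapters 4 and 5]{Don} and \cite{MMR}, and collected for manifolds like $X$ in \cite[Section 2]{HK11}.

\medskip

\noindent {\it Index.} The space $\B^*$ is a Hilbert manifold, and $F^+$ is a Fredholm section of a Hilbert bundle over it. The index depends only on $\kappa(A_0)$, on $b^+(X)$, and on the non-trivial flat limits \cite[Proposition 2.6]{HK11}. These are the same for $X$ as for $C$, so the index is $2m+1$.

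\medskip

\noindent {\it Slices.} Since $H^1(X;\Z/2)=0$ and $\kappa \neq 0$, a reducible connection $A$ has stabilizer $U(1)$ and preserves a splitting $E=L' \oplus \R$. Near a reducible instanton, $\B$ is the quotient of a ball in a slice $H_0 \oplus H_1$ by $U(1)$. Here $H_0$ consists of $\R$-valued forms, on which $U(1)$ acts trivially, and $H_1$ consists of $L'$-valued forms, on which it acts by scalars. The linearization of $F^+$ splits accordingly. On $H_0$ it is an isomorphism, because $b_1(X)=b^+(X)=0$. On $H_1$ it is therefore a complex linear operator of complex index $m+1$.

\medskip

\noindent {\it Convergence.} Since $1/a<4$, no bubbling occurs. Any sequence in $\M$ has a subsequence that converges on compact sets, after gauge transformations, to an instanton $A_\infty$. On each end there is a finite chain of non-flat instantons on cylinders, joining the limit of $A_\infty$ to that of $A_0$. The values of $\kappa$ on $A_\infty$ and on all of these instantons sum to $1/a$. If every chain is empty, the subsequence converges in $\M$. This is \cite[Theorem 6.3.3]{MMR}, in the form used in the proof of \cite[Proposition 2.9]{HK11}. It allows the intermediate flat connections to be degenerate.

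\medskip

In Case 2 we have $\tau^*L \cong \overline L$. Since $H^1(\bdy X;\Z)=0$, the isomorphism may be chosen to match the flat connections on the ends. So $\tau^*E \cong E$ compatibly with the ends, and $\tau$ induces an involution of $\B$ that preserves $\M$.

The next count is essentially that of \cite[Proposition 2.1]{HK12}.

\begin{lem}
\label{l:Odd}
The number of reducible points of $\M$ is odd. In Case 2, an odd number of them are fixed by $\tau$.
\end{lem}

\begin{proof}
Since $b_1(X)=b^+(X)=0$, each line bundle on $X$ carries a unique finite energy instanton up to gauge. So a reducible point is determined by the pair $\pm e'$, where $e'$ is the Euler class of $L'$. This class satisfies $e' \equiv e \pmod 2$ and $e' \cdot e'=-1/a$. By the decomposition of $H^2(X)$, it follows that $\pm e'=e+t$ for some $t \in H^2(V)$.

Conversely, every $t$ occurs. To see this, consider the $\R^3$-bundle over $V$ obtained by stabilizing the flat line bundle with Euler class $t$. It is trivialized over $\bdy V$ by its flat connection. The obstructions to extending this trivialization are a class in $H^2(V,\bdy V;\Z/2)=0$ and the relative Pontryagin number, which vanishes by flatness. So the bundle determined by $e+t$ is isomorphic to $E$, compatibly with the ends.

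There are thus $|H^2(V)|$ reducible points, which is an odd number. An involution of a set of odd size has an odd number of fixed points.
\end{proof}

We call a reducible point of $\M$ a {\it vertex} if we are in Case 1, or if we are in Case 2 and it is fixed by $\tau$.

Suppose in Case 2 that $[A] \in \B^*$ is fixed by $\tau$. Then there is a unique lift $\tau_A$ of $\tau$ to $E$ that preserves $A$, and its square is the identity. Let $u_A$ be its action on the fiber $E_x$. The fixed set of $\tau$ in $\B^*$ is a closed submanifold. Over it, $F^+$ is a Fredholm section of the bundle of $\tau_A$-invariant forms. Both the index of this section and the order of $u_A$ are locally constant.

\begin{lem}
\label{l:RealSlice}
In Case 2, let $[A]$ be a vertex. Near $[A]$, the fixed set of $\tau$ in $\B$ is the quotient of a ball in a real slice $H_0^\tau \oplus H_1^\tau$ by the involution $(1,-1)$. The linearization of $F^+$ is an isomorphism on $H_0^\tau$ and has real index $m+1$ on $H_1^\tau$. At nearby irreducible fixed points, $u$ has order two and its axis is a fixed real line in $L'_x$.
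\end{lem}

\begin{proof}
Choose a lift $\tau_A$ that preserves $A$. It preserves the splitting $E=L' \oplus \R$. Modulo torsion we have $\tau^*e'=-e'$, so $\tau_A$ is antilinear on $L'$. Its square lies in the stabilizer of $A$. An antilinear isometry of the line $L'_x$ is a reflection, so this square is the identity at $x$, and hence everywhere. Thus $\tau_A$ is a real structure on $H_1$ and on the target of the linearization, and it commutes with the linearization. Let $H_i^\tau$ be the invariant subspaces. The claims about the linearization follow.

A point $\xi$ of the slice represents a fixed class exactly when $\tau_A\xi=z^2\xi$ for some $z \in U(1)$. In that case $z\xi$ is invariant. Two invariant points with non-zero $H_1$ component are equivalent exactly when they differ by $\pm 1 \in U(1)$. This gives the local model. Finally, $\tau_A$ preserves every connection in the real slice, so $u$ is its value at $x$. This is the rotation by $\pi$ about the line in $L'_x$ fixed by the reflection.
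\end{proof}

\begin{dfn}
In Case 1, let $\B'=\B^*$ and $d=2m$. Let $\omega \in H^2(\B';\Z/2)$ be the second Stiefel--Whitney class of the base point bundle, whose fiber at $[A]$ is $E_x$.

In Case 2, let $\B'$ be the union of those components of the fixed set of $\tau$ in $\B^*$ whose closure contains a vertex, and let $d=m$. Let $\omega \in H^1(\B';\Z/2)$ be the first Stiefel--Whitney class of the line bundle whose fiber at $[A]$ is the axis of $u_A$.
\end{dfn}

In both cases $F^+$ is a Fredholm section of index $d+1$ over $\B'$, and $\omega^m$ has degree $d$. Let $\M'$ be the union of $\M \cap \B'$ and the vertices. It is a closed subset of $\M$.

We now record the restriction of a connection to $Y$ by finitely many holonomies. Choose smooth loops $\gamma_1,\dots,\gamma_k$ that generate $\pi_1(Y,x)$. In Case 1 let $P=SO(3)^k$. In Case 2 let $P$ be the product of $SO(3)^k$ with the set of elements of order two. The group $SO(3)$ acts on $P$ by conjugation. Taking holonomies around the $\gamma_i$, together with $u_A$ in Case 2, defines a map
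\[h \colon \B' \to P/SO(3).\]
Let $P^* \subset P/SO(3)$ be the manifold of free orbits. It carries a principal $SO(3)$-bundle, and in Case 2 the line bundle formed by the axis of the last coordinate. These define a class $\omega$ on $P^*$, as above. Over $h^{-1}(P^*)$, the class $\omega$ of $\B'$ is pulled back from this one.

\begin{dfn}
Let $\F \subset P/SO(3)$ be the compact set given by the representations $\rho$ of $\pi_1(Y)$ with $\cs(\rho)=-1/a$ in Case 1, and by the pairs $(\rho,u) \in T(K_1 \# \cdots \# K_r)$ with $\cs(\rho)=-1/a$ in Case 2.
\end{dfn}

Since $-1/a \notin \Lambda_v$, Lemma \ref{l:Free} shows that $\F \subset P^*$. This is where we need $a$ to be even.

\begin{lem}
\label{l:Ends}
Suppose a sequence $[A_i]$ in $\M \cap \B'$ has no subsequence converging in $\M'$. Then after passing to a subsequence, $h([A_i])$ converges to a point of $\F$.
\end{lem}

\begin{proof}
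Pass to a subsequence with limit $A_\infty$, as in the convergence statement. As $\M'$ is closed, some chain is non-empty. For a non-flat instanton on a cylinder, $\kappa$ is positive and is congruent to a difference of Chern--Simons invariants. On a lens space end it is therefore at least $1/a_j$ for some $j$. Since $1/a_j>1/a$, the chains on these ends are empty. On the end $\#^c\Sigma$ it is at least $1/a$, by Lemma \ref{l:Denominators}. So the chain on this end accounts for all of $\kappa$. It follows that $A_\infty$ is flat, and that it has the same limits as $A_0$ on the lens space ends.

Let $\rho$ be the holonomy of $A_\infty$ on $Y$, and let $\ell \in \R/\Z$ be the sum of the Chern--Simons invariants of the lens space limits. The boundary of $Q \cup W$ consists of $Y$ and the lens spaces. Computing $\kappa$ on this manifold with $A_0$ gives $\ell=1/a$. Computing with $A_\infty$ gives $\cs(\rho)+\ell=0$. Hence $\cs(\rho)=-1/a$.

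The holonomies of $A_i$ converge to those of $A_\infty$, which proves the lemma in Case 1. In Case 2 we may also assume that $u_{A_i}$ converges, to an element $u$ of order two. Conjugation by $u_{A_i}$ carries the holonomy of $A_i$ around any loop $\gamma$ to its holonomy around $\tau\gamma$. In the limit we obtain $\rho \circ \tau_*=u\rho u^{-1}$.
\end{proof}

\begin{lem}
\label{l:Vanishing}
If the conclusion of Proposition \ref{p:Dimension} fails, then $\omega^m$ vanishes on an open neighborhood $U \subset P^*$ of $\F$.
\end{lem}

\begin{proof}
Join $x$ by a path to a base point in each summand $Y_j$, and use these paths to restrict each $\rho$ to representations $\rho_j$ of the groups $\pi_1(Y_j)$. In Case 2 take the paths inside the fixed circle of $\tau$. Then $(\rho_j,u)$ is a point of $T(K_j)$.

On $\F$ we have $\sum_j \cs(\rho_j)=-1/a \notin \Lambda_v$. As $\Lambda_v$ is a subgroup, $\cs(\rho_j) \notin \Lambda_v$ for some $j$. Let $\F_j \subset \F$ be the set on which $j$ is the first such index. Since $\cs$ is locally constant, the $\F_j$ partition $\F$ into sets that are both open and closed.

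Restriction maps $\F_j$ to $R_v(Y_j)$ in Case 1, and to $T_v(K_j)$ in Case 2. By Lemma \ref{l:Free}, the target is the quotient of a free $SO(3)$ action. The restriction map is induced by an equivariant map, which in Case 2 preserves $u$. Hence $\omega|_{\F_j}$ is pulled back from the target. By assumption the target is a compact semialgebraic set of dimension less than $d$, so $\omega^m$ vanishes on $\F_j$.

Thus $\omega^m$ vanishes on $\F$. By the continuity of \v Cech cohomology, it vanishes on a neighborhood of $\F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:Dimension}]
Suppose the conclusion fails, and let $U$ be as in Lemma \ref{l:Vanishing}. Choose a smooth function $P^* \to [0,1]$ that has compact support in $U$ and equals $1$ near $\F$. Compose it with $h$ and extend by zero to get a smooth function $f$ on $\B'$. The holonomies at a vertex do not form a free orbit, so $f$ vanishes near the vertices. By Lemma \ref{l:Ends}, the set $\M' \cap \{f \le 1/2\}$ is compact.

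We make the equation transverse along this compact set, beginning at the vertices. The following is the usual local perturbation \cite[Chapter 4]{DK}. In the slice at a vertex (the real slice, in Case 2), add to $F^+$ a small finite rank linear map on $H_1$ (or $H_1^\tau$), multiplied by an invariant cutoff function. Choose the map to be equivariant for the stabilizer, and to make the linearization surjective. Take the cutoff to be supported in a closed ball on which $F^+$ is proper and $f=0$. Then compactness is preserved, and no new reducible solution appears.

By the implicit function theorem, the zero set near the vertex is now modeled on $\C^{m+1}/U(1)$ in Case 1, and on $\R^{m+1}/\pm 1$ in Case 2. Its link is $\C P^m$ or $\R P^m$. In Case 1 the base point bundle restricts on the link to the sum of a Hopf bundle and a trivial line. In Case 2, $-1$ reverses the axis of $u$ by Lemma \ref{l:RealSlice}, so the axis bundle restricts to the tautological line bundle. Either way, $\omega^m$ evaluates to $1$ on the link.

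Delete small open cones about the vertices. What remains of the zero set in $\{f \le 1/2\}$ is a compact subset of $\B'$, and the section is transverse near the links. A Fredholm section is locally proper. So we may choose finitely many sections that span the cokernel of the linearization at each point of this compact set, and that are supported away from the links in a closed neighborhood on which our section is proper. Add a small generic combination of them. By Sard's theorem the new zero set is transverse in $\{f \le 1/2\}$, and it is still compact there.

Let $t \in (0,1/2)$ be a regular value of $f$ on this zero set. The part where $f \le t$ is a compact $(d+1)$-manifold in $\B'$. Its boundary consists of the links of the vertices, together with a closed manifold on which $f=t$. The class $\omega^m$ evaluates to zero on the whole boundary. It also evaluates to zero on the part where $f=t$, since that part lies in $h^{-1}(U)$. Hence the number of vertices is even, contradicting Lemma \ref{l:Odd}.
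\end{proof}

\section{Surfaces after cobordism and concordance}
\label{s:Proofs}

Both theorems now follow by comparing Lemma \ref{l:FewSurfaces} with Proposition \ref{p:Dimension}. We repeat each statement before its proof.

\bigskip
\noindent {\bf Theorem \ref{t:Manifolds}.} {\it For $N \ge 0$, let $\Theta_N \subset \Theta$ be the subgroup generated by the irreducible homology spheres $Y$ with $s(Y) \le N$. Then:
	\begin{enumerate}
		\item $\Theta/\Theta_N$ has infinite rank for every $N$.
		\item $\Sigma(2,3,11,13)$ has infinite order in $\Theta/\Theta_0$.
	\end{enumerate}}

\begin{proof}
Let $m=2N+1$. We claim that the manifolds $\Sigma_{m,v}$ of Lemma \ref{l:Family}, for $v=1,2,\dots$, are linearly independent in $\Theta/\Theta_N$.

Suppose a non-trivial combination of them lies in $\Theta_N$. Let $v$ be the largest index with a non-zero coefficient $c$. After changing the sign of the relation, we may assume $c>0$. Then $\#^c\Sigma_{m,v}$ is homology cobordant to a sum $Y_1 \# \cdots \# Y_r$, in which each summand is of one of two kinds:
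	\begin{enumerate}
		\item $Y_j$ is irreducible and $s(Y_j) \le N$. Then $\dim R(Y_j) \le 4N<2m$, by Lemma \ref{l:FewSurfaces}.
		\item $Y_j=\pm\Sigma_{m,w}$ for some $w<v$. Then $R_v(Y_j)$ is empty, by Lemma \ref{l:Denominators}.
	\end{enumerate}
This contradicts the first part of Proposition \ref{p:Dimension}, and the claim follows. When $N=0$, the first member of the family is $\Sigma_{1,1}=\Sigma(2,3,11,13)$.
\end{proof}

\bigskip
\noindent {\bf Theorem \ref{t:Knots}.} {\it For $N \ge 0$, let $\mathcal C_N \subset \mathcal C$ be the subgroup generated by the knots $K$ with $s(K) \le N$. Then:
	\begin{enumerate}
		\item $\mathcal C/\mathcal C_N$ has infinite rank for every $N$.
		\item The pretzel knot $P(-2,3,11,13)$ has infinite order in $\mathcal C/\mathcal C_0$.
	\end{enumerate}}

\begin{proof}
Let $m=4N+1$, and let $J_v=K_{\Sigma_{m,v}}$. Suppose a non-trivial combination of the $J_v$ lies in $\mathcal C_N$. As before, there are $v \ge 1$ and $c>0$ for which $\#^c J_v$ is concordant to a sum $K_1 \# \cdots \# K_r$, where each summand satisfies one of the following:
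	\begin{enumerate}
		\item $s(K_j) \le N$. Then $\dim T(K_j) \le 4N<m$, by Lemma \ref{l:FewSurfaces}.
		\item $K_j=\pm J_w$ for some $w<v$. Then $T_v(K_j)$ is empty, by Lemma \ref{l:Denominators}.
	\end{enumerate}
This contradicts the second part of Proposition \ref{p:Dimension}. So the $J_v$ are linearly independent in $\mathcal C/\mathcal C_N$. When $N=0$ we may take $J_1$ to be $P(-2,3,11,13)$ or its mirror image. Taking mirror images is an automorphism of $\mathcal C$ that preserves $\mathcal C_0$, so both have infinite order in the quotient.
\end{proof}

\end{document}
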